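\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,chngcntr}

\counterwithout{subsection}{section}
\counterwithin{equation}{subsection}
\renewcommand{\theenumi}{\roman{enumi}}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{remark}
\newtheorem*{note}{Note}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\JJ}{\mathcal{J}}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Reider's birationality theorem in all dimensions}
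\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a nef divisor on a smooth complex projective variety $X$ of dimension $n$, with $L^n>(n+1)^n$. We show that either $|K_X+L|$ defines a birational map, or $X$ has a rational fibration whose general fiber $F$ has dimension $0<d<n$ and degree $L^d\cdot F<(n+1)^d$. For $n=2$, this is a theorem of Reider. We also obtain explicit fibration theorems for varieties of general type with a non-birational pluricanonical map, and for Fano varieties whose degree exceeds that of projective space.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Results}

On a surface, an adjoint linear series of large degree can only fail to be birational because of a pencil of curves of small degree. In this paper we prove the corresponding statement in every dimension.

We begin with a review of what is known. Let $X$ be a smooth projective variety of dimension $n$ over $\CC$, and let $L$ be a nef and big divisor on $X$.
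\begin{enumerate}
\item By \cite{Reider}, if $n=2$ and $L^2\geq 10$, and if $|K_X+L|$ is not birational, then $X$ has a base point free pencil of curves $F$ with $L\cdot F\leq 2$.
\item By \cite{AS} and \cite[\S5]{KollarPairs}, the series $|K_X+L|$ separates two points as soon as, for every subvariety $Z$ of dimension $d>0$ through one of them, the number $(L^d\cdot Z)^{1/d}$ exceeds a bound that is quadratic in $n$. Recently, Han \cite{Han} obtained a linear bound in Fujita's freeness conjecture, and that conjecture is proved in \cite{OpenAI}.
\item If $|K_X+L|$ is not birational, (ii) produces subvarieties of bounded degree that cover $X$, but many of them may pass through a general point. Fibrations have been obtained when the degree of $X$ is very large compared with that of the subvarieties. See \cite{Nakamaye,HK} for Seshadri constants, \cite{McKernan} for covering families of log canonical centers, and \cite{Todorov,ChenJiang,Lacini} for pluricanonical maps.
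\end{enumerate}

This leaves open whether Reider's dichotomy holds in higher dimension, with the constant $n+1$ suggested by Fujita's conjectures. We show that it does. By a \emph{rational fibration} we mean a dominant rational map $f\colon X\dashrightarrow Y$ with irreducible general fiber. Fibers are always replaced by their closures in $X$.

\begin{introthm}\label{thm:reider}
Let $X$ be a smooth projective variety of dimension $n$, and let $L$ be a nef divisor with $L^n>(n+1)^n$. If $|K_X+L|$ does not define a birational map, then there is a rational fibration $f\colon X\dashrightarrow Y$ whose general fiber $F$ has dimension $0<d<n$ and satisfies
\[
L^d\cdot F<(n+1)^d .
\]
\end{introthm}

For $n=2$, the Hodge index theorem gives $F^2=0$, and we recover (i) exactly. For $n\geq 3$, we do not assert that $f$ is a morphism. Applied to multiples of a nef and big divisor $L$, the theorem shows that $|K_X+(n+2)L|$ is always birational, and that $|K_X+(n+1)L|$ is birational unless $L^n=1$.

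\begin{note}
The line bundle $\OO(n+1)$ on $\PP^n$ shows that the hypothesis on $L^n$ is sharp. In the conclusion, $n+1$ cannot be replaced by $n$. Indeed, take $n\geq2$ and $L=\OO(n,b)$ on $\PP^{n-1}\times\PP^1$, with $b\gg0$. Then $|K_X+L|$ is not birational, and every subvariety $Z$ of dimension $d$ has $L^d\cdot Z\geq n^d$.
\end{note}

The fibers that we construct are log canonical centers, and so their canonical class is controlled by subadjunction. For pluricanonical maps, this leads to the following statement.

\begin{introcor}\label{cor:pluri}
Let $X$ be a smooth projective variety of general type and dimension $n$, and let $m\geq2$. Suppose that $|mK_X|$ is not birational and that
\[
\vol(X)>\Bigl(\frac{n+1}{m-1}\Bigr)^{n}.
\]
Then $X$ has a rational fibration with fibers of dimension $0<d<n$, such that a resolution $\widetilde F$ of a very general fiber satisfies
\[
\vol(\widetilde F)<\Bigl(\frac{m(n+1)}{m-1}\Bigr)^{d}.
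\]
\end{introcor}

For example, a threefold of volume $>64$ with non-birational bicanonical map is birationally fibered by curves of genus $\leq4$ or by surfaces of volume $\leq63$. For comparison with the threshold $(n+1)^n$ for $m=2$, note that a smooth double cover of $\PP^n$ branched in degree $4n+2$ has volume $2n^n$ and non-birational bicanonical map.

K.~Fujita \cite{Fujita} proved that K\"ahler-Einstein Fano manifolds have degree at most $(n+1)^n$. We show that a larger degree also has a birational consequence.

\begin{introcor}\label{cor:fano}
Let $X$ be a klt Fano variety of dimension $n$ with $(-K_X)^n>(n+1)^n$. Then $X$ has an $\Aut(X)$-equivariant rational fibration whose general fiber $F$ is uniruled, of dimension $0<d<n$, and satisfies $(-K_X)^d\cdot F<(n+1)^d$. In particular, $X$ is birational to a Mori fiber space over a base of positive dimension.
\end{introcor}

Thus birationally rigid, and more generally birationally solid, Fano varieties have degree at most $(n+1)^n$. The threshold in the corollary is sharp, because $\PP^n$ has no nontrivial equivariant fibration.

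All three results come from the following theorem, in which the canonical class plays no role. We write $F_x$ for the fiber through a point $x$.

\begin{introthm}\label{thm:main}
Let $X$ be a normal projective variety of dimension $n$, and let $L$ be an ample $\QQ$-Cartier $\QQ$-divisor with $L^n>(n+1)^n$. Then there is a rational fibration $f\colon X\dashrightarrow Y$, with fibers of dimension $0\leq d<n$, such that the following holds for all points $x\neq y$ outside a countable union of proper subvarieties of $X$.
\begin{enumerate}
\item If $d>0$, then $L^d\cdot F_x<(n+1)^d$.
\item There is an effective $\QQ$-divisor $D\sim_{\QQ}L$ such that $(X,D)$ is log canonical at $x$ and has $F_x$ as a log canonical center.
\item If $d=0$, then $D$ can be chosen so that, in addition, $(X,D)$ is not log canonical at $y$.
\end{enumerate}
\end{introthm}

The proof minimizes an exponential mean of vanishing orders over all valuations whose center contains a given point. Several ingredients come from the theory of K-stability. The functional is a finite-level version of the one in \cite{HanLi,BLXZ}. To our knowledge, a minimization of the same kind underlies \cite{OpenAI}, although we use no result from that paper. The idea of deducing convexity from the summation formula for multiplier ideals is due to Xu and Zhuang \cite{XZ}. The use of bases adapted to two filtrations follows \cite{AZ}, and the hypothesis on $L^n$ enters as in \cite{Fujita}.

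What we add rests on the fact that the minimum has the same value at all very general points. This forces the minimizing centers to be the fibers of a map. It also makes the divisor constructed at one point singular at a second point, at no extra cost. Finally, it allows us to bound the degree of a center by counting lattice points at a general point of that center.

\section{Preliminaries}

\subsection{Valuations and adapted bases}\label{scn:val}

Let $X$ be a normal variety, $X^\circ$ its smooth locus, and $x\in X^\circ$ a closed point. A \emph{model} consists of a proper birational morphism $\pi\colon X'\to X^\circ$ from a smooth variety, together with a simple normal crossing divisor $E=\sum E_i$ that contains all exceptional divisors. A model \emph{resolves} a divisor on $X$ if the pullback of that divisor is supported in $E$.

A \emph{stratum} is a component $W$ of an intersection $\bigcap_{i\in I}E_i$. Real weights $\xi_i\geq0$, for $i\in I$, define a monomial valuation $v$ at the generic point of $W$, with log discrepancy
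\[
A(v)=\sum_{i\in I}\xi_iA(E_i),\qquad A(E_i)=1+\ord_{E_i}K_{X'/X^\circ}.
\]
If all weights are positive, the center of $v$ on $X$ is the closure of $\pi(W)$. Valuations of this form are called quasi-monomial. We denote by $\Val_x$ the set of quasi-monomial valuations whose center \emph{contains} $x$, including the trivial valuation.

We use the following standard facts; see \cite{JM} and \cite[Chapter~9]{Lazarsfeld}.
\begin{itemize}
\item[(V1)] Given a model, every $v\in\Val_x$ has a \emph{retraction} $v'\in\Val_x$. It is monomial on that model, satisfies $A(v')\leq A(v)$, and agrees with $v$ on all divisors that the model resolves.
\item[(V2)] Given $v\in\Val_x$ and finitely many divisors, there is a model that resolves these divisors and on which $v$ is monomial.
\item[(V3)] For an effective $\RR$-divisor $D$, the pair $(X,D)$ is log canonical (lc) at $x$ if and only if $v(D)\leq A(v)$ for all $v\in\Val_x$. It is klt at $x$ if and only if the inequality is strict for all nontrivial $v\in\Val_x$.
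\item[(V4)] For $v\in\Val_x$ and $0\neq g\in\OO_{X,x}$, one has $v(g)\leq A(v)\ord_x(g)$. This says that the log canonical threshold of $g$ at $x$ is at least $1/\ord_x(g)$.
\end{itemize}

Let $V$ be a finite-dimensional space of sections of a line bundle. A basis $s_1,\dots,s_N$ of $V$ is \emph{adapted} to $v$ if each subspace $\{s\in V\mid v(s)\geq\lambda\}$ is spanned by a part of the basis. Any two valuations have a common adapted basis; see for instance \cite[Lemma~3.1]{AZ}. An arbitrary basis has at most as many members in each of these subspaces as an adapted one. Hence, for every decreasing function $\phi$, the sum $\sum_j\phi(v(s_j))$ is smallest when the basis is adapted.

\subsection{Sums of valuations}

We need the summation formula for multiplier ideals, in the form proved in \cite{Takagi,JowMiller}.

\begin{theorem}\label{thm:summation}
Let $\mathfrak a_1,\dots,\mathfrak a_r$ be nonzero ideal sheaves on a smooth variety, and let $c>0$. Then
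\[
\JJ\bigl((\mathfrak a_1+\dots+\mathfrak a_r)^c\bigr)
=\sum_{\substack{c_1+\dots+c_r=c\\ c_j\geq0}}
\JJ(\mathfrak a_1^{c_1}\cdots\mathfrak a_r^{c_r}).
\]
\end{theorem}

The sum of two valuations is not a valuation. The next lemma, which is a variant of an argument in \cite{XZ}, supplies a substitute.

\begin{lemma}\label{lem:sum}
Let $v_0,v_1\in\Val_x$, and let $g_1,\dots,g_r\in\OO_{X,x}$ be nonzero. Then there is $v\in\Val_x$ such that
\[
A(v)\leq A(v_0)+A(v_1)\qquad\text{and}\qquad
v(g_j)\geq v_0(g_j)+v_1(g_j)\quad\text{for all $j$.}
\]
\end{lemma}

\begin{proof}
Put $A=A(v_0)+A(v_1)$ and $\lambda_j=v_0(g_j)+v_1(g_j)$. We may discard the $g_j$ with $\lambda_j=0$. If none remain, take $v$ trivial. Otherwise one of $v_0,v_1$ is nontrivial, and $A>0$.

For an integer $m\geq1$, set
\[
e_j=\lceil m/\lambda_j\rceil,\qquad c=\lceil mA\rceil/m^2,\qquad
\mathfrak a=(g_1^{e_1},\dots,g_r^{e_r}).
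\]
We claim that $\JJ(\mathfrak a^c)$ is nontrivial at $x$. If not, Theorem~\ref{thm:summation} gives numbers $c_j\geq0$ with sum $c$, such that $D=\sum c_je_j\dv(g_j)$ is klt at $x$. Then (V3) leads to the contradiction
\[
A>v_0(D)+v_1(D)=\sum_j c_je_j\lambda_j\geq cm\geq A.
\]

There is therefore a prime divisor $G$ over $X$, whose center contains $x$, with $c\,e_j\ord_G(g_j)\geq A(G)$ for every $j$. The valuation $u_m=(A/A(G))\ord_G$ has log discrepancy $A$, and $u_m(g_j)\geq A/(ce_j)$. This lower bound tends to $\lambda_j$ as $m\to\infty$.

Retract all the $u_m$ to a fixed model that resolves the divisors of the $g_j$. After passing to a subsequence, the retractions belong to a single stratum. Their weights are bounded by $A$, so we may assume that they converge. The limit lies in $\Val_x$, because letting weights become zero can only enlarge the center. It has the required properties, since $A(v)$ and $v(g_j)$ are linear functions of the weights.
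\end{proof}

\subsection{Lattice points and Hilbert functions}

We write $\NN=\{0,1,2,\dots\}$, and denote by $|\beta|$ the sum of the coordinates of a vector $\beta\in\RR_{\geq0}^d$.

\begin{lemma}\label{lem:lattice}
Let $d\geq1$, and let $B,B'\subseteq\NN^d$ be finite and nonempty. Then
\begin{gather}
\frac1{\#B}\sum_{\beta\in B}|\beta|\ \geq\ \frac d{d+1}\,(d!\,\#B)^{1/d}-\frac d2,
\label{eq:moment}\\
\bigl(\#(B+B'+\{0,1\}^d)\bigr)^{1/d}\ \geq\ (\#B)^{1/d}+(\#B')^{1/d}.
\label{eq:BM}
\end{gather}
\end{lemma}

\begin{proof}
The set $B+[0,1]^d$ has volume $\#B$, and the mean of $|\beta|$ over it exceeds the mean over $B$ by $d/2$. Among subsets of $\RR^d_{\geq0}$ with that volume, the mean is smallest for the simplex $|\beta|\leq(d!\,\#B)^{1/d}$. This gives \eqref{eq:moment}.

Inequality \eqref{eq:BM} is the Brunn-Minkowski inequality for $B+[0,1]^d$ and $B'+[0,1]^d$, whose sum is $(B+B'+\{0,1\}^d)+[0,1]^d$.
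\end{proof}

The point of the following well-known estimate is that it is uniform in $F$.

\begin{lemma}\label{lem:hilbert}
Let $F\subsetneq\PP^N$ be an irreducible variety of dimension $d$ and degree at least $e$, where $e\geq1$ is an integer. For $j\geq e$, the forms of degree $j$ restrict to a space of dimension at least $e(j-e)^d/d!$ on $F$.
\end{lemma}

\begin{proof}
In general coordinates, projection to $[t_0:\dots:t_{d+1}]$ maps $F$ onto an irreducible hypersurface of degree $\deg F$, whose equation is monic in $t_{d+1}$. The monomials of degree $j$ in $t_0,\dots,t_{d+1}$ that have degree $<e$ in $t_{d+1}$ are therefore linearly independent on $F$. Their number is $\sum_{i=0}^{e-1}\binom{j-i+d}{d}\geq e(j-e)^d/d!$.
\end{proof}

\section{Proof of the main theorem}

\subsection{Strategy of the proof}\label{scn:strategy}

Let $X$ and $L$ be as in Theorem~\ref{thm:main}. Fix a very ample divisor $H$, and positive real numbers $\gamma$ and $T$ such that
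\begin{equation}\label{eq:constants}
\frac n{n+1}\,(L^n)^{1/n}>n+\gamma\qquad\text{and}\qquad L\cdot H^{n-1}\leq T.
\end{equation}
Put $a=\gamma^2/(2T^3)$. Since $a>0$ and $\int_0^1(1-\tau)^n\,d\tau=1/(n+1)$, we can fix a real number $\mu$ with
\begin{equation}\label{eq:mu}
\Bigl(\int_0^1(1-\tau)^ne^{a\tau}\,d\tau\Bigr)^{-1}<\mu<n+1.
\end{equation}
We shall prove part (i) of Theorem~\ref{thm:main} with $\mu$ in place of $n+1$. For the applications, it matters that $\mu$ depends only on $n$, $\gamma$ and $T$.

Fix an integer $q\geq1$ such that $qL$ is a very ample Cartier divisor. The letters $k$ and $l$ will denote positive multiples of $q$. Put $V_k=H^0(X,\OO_X(kL))$ and $N_k=\dim V_k$. For a quasi-monomial valuation $v$ and a basis $\mathbf s=(s_j)$ of $V_k$, define
\[
\Phi_k(v,\mathbf s)=A(v)+\log\Bigl(\frac1{N_k}\sum_je^{-v(s_j)/k}\Bigr).
\]
Let $\Phi_k(v)$ be the minimum over all bases. It is attained by every basis adapted to $v$. For $x\in X^\circ$, set
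\[
h_k(x)=\inf_{v\in\Val_x}\Phi_k(v).
\]
A valuation $v\in\Val_x$ with $\Phi_k(v)=h_k(x)$ is called a \emph{minimizer at $x$}, of level $k$.

The proof has four steps.
\begin{enumerate}
\item We show that minimizers exist, that $h_k(x)$ is bounded, and that minimizers have log discrepancy at least $a$ when $k$ is large.
\item We show that among the centers of the minimizers at $x$ there is a smallest one. For very general $x$, these centers are the fibers of a rational fibration.
\item We show that the center of a minimizer is an lc center of a weighted average of the divisors of an adapted basis.
\item We bound the degree of the center for a suitable $k$, by comparing level $k$ with the lower levels.
\end{enumerate}

\subsection{Minimizing valuations}

In this section, $x\in X^\circ$ is arbitrary.

\begin{lemma}\label{lem:exists}
For every $k$, there is a minimizer at $x$ of level $k$.
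\end{lemma}

\begin{proof}
Fix a basis $\mathbf s$ and a model that resolves all $\dv(s_j)$. By (V1), in computing the infimum of $\Phi_k(\,\cdot\,,\mathbf s)$ we only need valuations that are monomial along a stratum whose image contains $x$. For such a stratum, the function to be minimized is
\begin{equation}\label{eq:cone}
\xi\mapsto\sum_{i\in I}\xi_iA(E_i)
+\log\Bigl(\frac1{N_k}\sum_j\exp\Bigl(-\frac1k\sum_{i\in I}\xi_i\ord_{E_i}(s_j)\Bigr)\Bigr)
\end{equation}
on $\RR_{\geq0}^I$. Some $s_j$ does not vanish at $x$, so the second term is at least $-\log N_k$. Hence \eqref{eq:cone} attains its minimum.

The bases of $V_k$ are parametrized by a variety. By generic smoothness and noetherian induction, the models can be chosen in finitely many families. Only finitely many arrays of integers $A(E_i)$ and $\ord_{E_i}(s_j)$ then occur, and hence only finitely many functions \eqref{eq:cone}. The infimum over all $v$ and $\mathbf s$ is therefore attained.
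\end{proof}

\begin{lemma}\label{lem:bounds}
The sequence $h_k(x)$ is bounded. For all sufficiently large $k$, independently of $x$, every minimizer $v$ at $x$ satisfies $A(v)\geq a$.
\end{lemma}

\begin{proof}
The trivial valuation gives $h_k(x)\leq0$. For the lower bound, let $v\in\Val_x$, and put $A=A(v)$ and $r=\lfloor k/(q(1+A))\rfloor$. Since $r\leq k/q$, the space $V_k$ generates $r$-jets at $x$. By (V4), a section with $v(s)>Ar$ has $\ord_x(s)>r$. An adapted basis therefore contains at least
\[
\binom{r+n}{n}\geq\frac{k^n}{n!\,q^n(1+A)^n}
\]
members with $v(s_j)\leq Ar\leq k$. As $N_k=O(k^n)$, we obtain
\[
\Phi_k(v)\geq A-n\log(1+A)-C
\]
for a constant $C$ independent of $k$ and $v$. The right-hand side is bounded below.

For the second assertion, note that every nonzero $s\in V_k$ has $\ord_x(s)\leq kL\cdot H^{n-1}\leq kT$. Choose local coordinates at $x$, and a basis $\mathbf s$ whose members have distinct lowest monomials in the graded lexicographic order. The numbers $m_j=\ord_x(s_j)/k$ lie in $[0,T]$. By \eqref{eq:moment}, their mean is at least
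\[
\frac n{n+1}\cdot\frac{(n!\,N_k)^{1/n}}k-\frac n{2k},
\]
which exceeds $n+\gamma$ for large $k$, by \eqref{eq:constants}. Using $e^{-t}\leq1-t+t^2/2$ for $t\geq0$, and $\log(1+t)\leq t$, we find that
\[
\Phi_k(\varepsilon\ord_x,\mathbf s)\leq n\varepsilon-(n+\gamma)\varepsilon+\varepsilon^2T^2/2.
\]
With $\varepsilon=\gamma/T^2$, this gives $h_k(x)\leq-\gamma^2/(2T^2)$. On the other hand, (V4) gives $\Phi_k(v)\geq-A(v)T$ for every $v\in\Val_x$. A minimizer therefore has $A(v)\geq\gamma^2/(2T^3)=a$.
\end{proof}

From now on, we only consider minimizers of levels $k$ for which the second assertion of the lemma holds. Their centers are proper subvarieties of $X$.

\subsection{Construction of the fibration}

In this section and the next, the level $k$ is fixed.

\begin{lemma}\label{lem:smallest}
For every $x\in X^\circ$, there is a minimizer at $x$ whose center is contained in the center of every other minimizer at $x$.
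\end{lemma}

\begin{proof}
Let $v_0$ and $v_1$ be minimizers at $x$, with centers $Z_0$ and $Z_1$, and let $\mathbf s$ be a basis adapted to both. Apply Lemma~\ref{lem:sum} to $\frac12v_0$ and $\frac12v_1$. For the functions $g_j$, take local equations of the sections $s_j$, together with generators of the ideals of $Z_0$ and $Z_1$ at $x$.

The resulting valuation $v\in\Val_x$ is positive on these generators, so its center lies in $Z_0\cap Z_1$. By the Cauchy-Schwarz inequality,
\begin{align*}
\Phi_k(v)&\leq\frac{A(v_0)+A(v_1)}2
+\log\Bigl(\frac1{N_k}\sum_je^{-v_0(s_j)/2k}\,e^{-v_1(s_j)/2k}\Bigr)\\
&\leq\frac{\Phi_k(v_0)+\Phi_k(v_1)}2=h_k(x).
\end{align*}
Thus $v$ is again a minimizer at $x$. It follows that a minimizer whose center has minimal dimension has the required property.
\end{proof}

We denote this smallest center by $Z_k(x)$.

Choose a countable algebraically closed field $\Bbbk\subseteq\CC$ over which $X$ and $L$ are defined. Call a closed point of $X$ \emph{$\Bbbk$-general} if it lies on no proper subvariety defined over $\Bbbk$. These points form the complement of a countable union of proper subvarieties. If an irreducible subvariety contains one of them, then its very general point is $\Bbbk$-general.

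The group $\Aut(\CC/\Bbbk)$ acts on the scheme $X$, and permutes the $\Bbbk$-general points transitively. It acts semilinearly on $V_k$, and it acts on quasi-monomial valuations, preserving $A$ and $\Phi_k$. Consequently
\[
h_k(\sigma x)=h_k(x)\qquad\text{and}\qquad Z_k(\sigma x)=\sigma Z_k(x)
\]
for every $\sigma\in\Aut(\CC/\Bbbk)$. In particular, $h_k(x)$ has the same value $h_k$ at all $\Bbbk$-general points. The same holds for the dimension and the degree of $Z_k(x)$.

\begin{proposition}\label{prop:fibration}
There is a rational fibration $f_k\colon X\dashrightarrow Y_k$ whose fiber through every $\Bbbk$-general point $x$ is $Z_k(x)$. It is equivariant under all automorphisms of $X$ that preserve the isomorphism class of $\OO_X(qL)$.
\end{proposition}

\begin{proof}
Let $x$ be $\Bbbk$-general, and let $\Bbbk(x)\subseteq\CC$ be the field generated by its coordinates. This is a copy of the function field of $X$ over $\Bbbk$. The Chow point $[Z_k(x)]$ is fixed by $\Aut(\CC/\Bbbk(x))$, and is therefore defined over $\Bbbk(x)$. It thus determines a rational map $f_k$, defined over $\Bbbk$, from $X$ to a Chow variety. By transitivity, $f_k(y)=[Z_k(y)]$ for all $\Bbbk$-general $y$. Let $Y_k$ be the closure of the image.

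Suppose that $y\in Z_k(x)$ is $\Bbbk$-general. A minimizer at $x$ with center $Z_k(x)$ belongs to $\Val_y$, and it is a minimizer at $y$ because $h_k(y)=h_k(x)$. Hence $Z_k(y)\subseteq Z_k(x)$, and equality holds because the dimensions agree. Such points $y$ are dense in $Z_k(x)$, so $Z_k(x)$ lies in the fiber of $f_k$ through $x$.

Conversely, that fiber is a base change of the generic fiber of $f_k$ over $\Bbbk$, and so $\Bbbk$-general points are dense in each of its components. Every such point $y$ satisfies $y\in Z_k(y)=Z_k(x)$. The fiber is therefore equal to $Z_k(x)$. In particular, the general fiber of $f_k$ is irreducible.

Finally, an automorphism $g$ that preserves $\OO_X(qL)$ also preserves $\Phi_k$. Hence $Z_k(gx)=gZ_k(x)$ for all $x\in X^\circ$, which gives the equivariance.
\end{proof}

\subsection{Log canonical centers}

We now show that $f_k$ has properties (ii) and (iii) of Theorem~\ref{thm:main}.

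\begin{proposition}\label{prop:lc}
Let $x\neq y$ be $\Bbbk$-general points. There is an effective $\QQ$-divisor $D\sim_\QQ L$ such that $(X,D)$ is lc at $x$ and has $Z_k(x)$ as an lc center. If $Z_k(x)=\{x\}$, one can also arrange that $(X,D)$ is not lc at $y$.
\end{proposition}

\begin{proof}
Let $v$ and $v'$ be minimizers at $x$ and $y$, with centers $Z_k(x)$ and $Z_k(y)$. Choose a basis $\mathbf s$ adapted to both, and define
\[
w_j=\frac{e^{-v(s_j)/k}}{\sum_ie^{-v(s_i)/k}},\qquad
D_w=\frac1k\sum_jw_j\dv(s_j).
\]
The function $t\mapsto\Phi_k(tv,\mathbf s)$ has a minimum at $t=1$. Differentiating gives
\begin{equation}\label{eq:place}
v(D_w)=A(v).
\end{equation}
Next, let $u\in\Val_x$. Lemma~\ref{lem:sum}, applied to $v$ and $\varepsilon u$, shows that
\[
h_k\leq A(v)+\varepsilon A(u)
+\log\Bigl(\frac1{N_k}\sum_je^{-(v(s_j)+\varepsilon u(s_j))/k}\Bigr)
\]
for all $\varepsilon\geq0$, with equality at $\varepsilon=0$. Differentiating gives $u(D_w)\leq A(u)$. By (V3), the pair $(X,D_w)$ is lc at $x$.

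To study the point $y$, we use that $\Phi_k(v')=h_k=\Phi_k(v)$. By Jensen's inequality and \eqref{eq:place},
\begin{align*}
0=\Phi_k(v')-\Phi_k(v)
&=A(v')-A(v)+\log\sum_jw_je^{(v(s_j)-v'(s_j))/k}\\
&\geq A(v')-v'(D_w).
\end{align*}
The inequality is strict unless $v(s_j)-v'(s_j)$ is independent of $j$. Since $|kL|$ has no base points, $\min_jv(s_j)=\min_jv'(s_j)=0$. Equality therefore forces $v(s_j)=v'(s_j)$ for all $j$, so that $v$ and $v'$ define the same filtration of $V_k$.

If $Z_k(x)=\{x\}$, then also $Z_k(y)=\{y\}$. In this case equality would mean that the same sections vanish at $x$ and at $y$, which is impossible because $kL$ is very ample. Hence $v'(D_w)>A(v')$, and $(X,D_w)$ is not lc at $y$.

It remains to make the weights rational. By (V2), there is a model that resolves all $\dv(s_j)$, and on which $v$ is monomial with positive weights along a component $W$ of $\bigcap_{i\in I}E_i$. By \eqref{eq:place} and log canonicity, $\ord_{E_i}(D_w)=A(E_i)$ for $i\in I$.

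Consider the vectors $w'\geq0$ with $\sum w'_j=1$ that satisfy $\ord_{E_i}(D_{w'})\leq A(E_i)$ whenever $x\in\pi(E_i)$, with equality for $i\in I$. They form a rational polytope containing $w$. Take $D=D_{w'}$ for a rational point $w'$ of this polytope close to $w$. Then $D\sim_\QQ L$, the pair $(X,D)$ is lc at $x$, and the image $Z_k(x)$ of $W$ is an lc center. Failing to be lc at $y$ is an open condition on $w'$, so it is preserved as well.
\end{proof}

\subsection{The degree of the fibers}

The following proposition completes the proof of Theorem~\ref{thm:main}.

\begin{proposition}\label{prop:degree}
There are arbitrarily large $k$ such that the general fiber $F$ of $f_k$ is either a point, or has dimension $d>0$ and satisfies $L^d\cdot F<\mu^d$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:bounds}, the number $h=\liminf_kh_k$ is finite. Suppose that the assertion is false. Then there is an integer $0<d<n$, and a sequence of levels $k\to\infty$ with $h_k\to h$, along which $F=Z_k(x)$ has dimension $d$ and
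\begin{equation}\label{eq:contrary}
L^d\cdot F\geq\mu^d .
\end{equation}
Here $x$ is a fixed $\Bbbk$-general point. In the first three steps, we fix one of these levels $k$, and a minimizer $v$ at $x$ with center $F$.

\smallskip\noindent\emph{Step 1: Coordinates.}
Choose a model $\pi\colon X'\to X^\circ$ on which $v$ is monomial, with positive weights $\xi_1,\dots,\xi_r$, along a component $W$ of $E_1\cap\dots\cap E_r$. Then $W$ dominates $F$. Let $x'$ be a very general point of $W$, and put $x_1=\pi(x')$. The point $x_1$ is $\Bbbk$-general and is a smooth point of $F$. Moreover, $W\to F$ is smooth at $x'$, and $x'$ lies on no other component of $E$.

Choose $z_1,\dots,z_d$ in the maximal ideal of $\OO_{X,x_1}$ that restrict to local coordinates on $F$. Their pullbacks can be completed to local coordinates
\[
u_1,\dots,u_{n-d},\ z_1,\dots,z_d
\]
at $x'$, in which $u_i$ defines $E_i$ for $i\leq r$. Set $\xi_i=0$ for $i>r$. After trivializing $\OO_X(qL)$ near $x_1$, every $s\in V_l$ has an expansion $\sum c_{\alpha\beta}u^\alpha z^\beta$ at $x'$, and
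\[
v(s)=\min\{\xi\cdot\alpha\mid c_{\alpha\beta}\neq0\}.
\]

Order the exponents $(\alpha,\beta)\in\NN^{n-d}\times\NN^d$ first by $\xi\cdot\alpha$, then by $|\beta|$, and then lexicographically. This is a monomial order, and hence a well-ordering. For $s\neq0$, let $\nu(s)$ be the smallest exponent in its expansion. Then $\nu(ss')=\nu(s)+\nu(s')$. The function $\nu$ takes exactly $N_l$ values on $V_l\setminus\{0\}$, and any choice of one section for each value is a basis adapted to $v$. Define
\[
\Gamma_l(\alpha)=\{\beta\in\NN^d\mid(\alpha,\beta)\in\nu(V_l\setminus\{0\})\},
\qquad
S_l=\sum_\alpha\#\Gamma_l(\alpha)\,e^{-\xi\cdot\alpha/k}.
\]
The denominator in the exponent is $k$, for every $l$. We have
\[
h_k=\Phi_k(v)=A(v)+\log\frac{S_k}{N_k},\qquad
h_l\leq\Phi_l\Bigl(\frac lkv\Bigr)=\frac lkA(v)+\log\frac{S_l}{N_l}.
\]
Since $A(v)\geq a$, it follows that for $l\leq k$,
\begin{equation}\label{eq:lower}
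\frac{S_l}{S_k}\geq\frac{N_l}{N_k}\exp\Bigl(h_l-h_k+\Bigl(1-\frac lk\Bigr)a\Bigr).
\end{equation}

\smallskip\noindent\emph{Step 2: The sets $\Gamma_k(\alpha)$ are small on average.}
For those $\alpha$ with $\Gamma_k(\alpha)\neq\emptyset$, put
\[
p_\alpha=\frac{\#\Gamma_k(\alpha)\,e^{-\xi\cdot\alpha/k}}{S_k},\qquad
\rho_\alpha=\frac{(d!\,\#\Gamma_k(\alpha))^{1/d}}k,
\]
so that $\sum p_\alpha=1$.

For $\varepsilon>0$, let $v_\varepsilon$ be the monomial valuation with weight $\xi_i$ on $u_i$ and weight $\varepsilon$ on each $z_i$. Its center on $X$ is $x_1$, and $A(v_\varepsilon)=A(v)+d\varepsilon$. Let $\mathbf s$ be a basis of $V_k$ with distinct values $\nu(s_j)=(\alpha_j,\beta_j)$. Only the finitely many componentwise minimal exponents of $s_j$ matter in computing $v_\varepsilon(s_j)$. By our choice of order, we therefore have
\[
v_\varepsilon(s_j)=v(s_j)+\varepsilon|\beta_j|
\]
for all sufficiently small $\varepsilon$.

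As $x_1$ is $\Bbbk$-general, $\Phi_k(v_\varepsilon,\mathbf s)\geq h_k=\Phi_k(v,\mathbf s)$. Differentiating at $\varepsilon=0$ gives
\[
\sum_\alpha p_\alpha\cdot\frac1{\#\Gamma_k(\alpha)}\sum_{\beta\in\Gamma_k(\alpha)}\frac{|\beta|}k\ \leq\ d .
\]
Together with \eqref{eq:moment}, this yields
\begin{equation}\label{eq:average}
\sum_\alpha p_\alpha\rho_\alpha\leq(d+1)\Bigl(1+\frac1{2k}\Bigr).
\end{equation}

\smallskip\noindent\emph{Step 3: The sets $\Gamma_l(\alpha)$ grow quickly with $l$.}
Let $s$ be a section that does not vanish identically on $F$. The terms of its expansion with $\xi\cdot\alpha=0$ make up its restriction to $W$. That restriction is pulled back from $F$, and so it involves only the variables $z_i$. Hence $\nu(s)=(0,\beta)$, where $\beta$ is the smallest exponent of $s|_F$.

This has two consequences. First, because $qL$ is very ample, $\Gamma_q(0)$ contains $0$ and the standard basis vectors. Therefore $\{0,1\}^d\subseteq\Gamma_{dq}(0)$. Second, for every positive multiple $m$ of $q$, the number $\#\Gamma_m(0)$ is at least the dimension of the restriction of $V_m$ to $F$.

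By \eqref{eq:contrary}, the degree of $F$ in the embedding given by $|qL|$ is at least $e_0=\lceil(q\mu)^d\rceil$. Lemma~\ref{lem:hilbert} now shows that
\[
(d!\,\#\Gamma_m(0))^{1/d}\geq\mu(m-qe_0)\qquad\text{for $m\geq qe_0$.}
\]
Put $C=q(d+e_0)$, which is independent of $k$, and let $l\leq k-C$. Multiplication of sections gives
\[
\Gamma_l(\alpha)+\Gamma_{k-l-dq}(0)+\{0,1\}^d\subseteq\Gamma_k(\alpha).
\]
Whenever $\Gamma_l(\alpha)\neq\emptyset$, we therefore obtain from \eqref{eq:BM} that
\[
(d!\,\#\Gamma_l(\alpha))^{1/d}\leq k\rho_\alpha-\mu(k-l-C).
\]
Write $t_+=\max(t,0)$, and consider the non-increasing function
\[
g_k(\tau)=\sum_\alpha p_\alpha\Bigl(1-\frac{\mu\tau}{\rho_\alpha}\Bigr)_+^d .
\]
Summing over $\alpha$, we arrive at
\begin{equation}\label{eq:upper}
\frac{S_l}{S_k}\leq g_k\Bigl(\frac{k-l-C}k\Bigr).
\end{equation}

\smallskip\noindent\emph{Step 4: Passage to the limit.}
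We now let $k\to\infty$ along the chosen sequence. Fix $0<\tau<1$, and let $l$ be the largest multiple of $q$ with $l\leq(1-\tau)k-C$. Then $N_l/N_k\to(1-\tau)^n$. We also have $\liminf(h_l-h_k)\geq0$, because $h_k$ tends to the lower limit $h$ of the full sequence. By \eqref{eq:lower} and \eqref{eq:upper},
\[
\liminf_k g_k(\tau)\geq(1-\tau)^ne^{a\tau}.
\]
On the other hand, \eqref{eq:average} gives
\[
\int_0^1g_k(\tau)\,d\tau\leq\sum_\alpha\frac{p_\alpha\rho_\alpha}{\mu(d+1)}
\leq\frac1\mu\Bigl(1+\frac1{2k}\Bigr).
\]
By Fatou's lemma, $\int_0^1(1-\tau)^ne^{a\tau}\,d\tau\leq1/\mu$. This contradicts \eqref{eq:mu}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $f=f_k$ for a large $k$ as in Proposition~\ref{prop:degree}. Its fibers are proper subvarieties by Lemma~\ref{lem:bounds}. Assertion (i) holds with $\mu$ in place of $n+1$. Assertions (ii) and (iii) follow from Propositions~\ref{prop:fibration} and~\ref{prop:lc}.
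\end{proof}

\section{Applications}

\subsection{Birationality of adjoint linear series}

When the fibers in Theorem~\ref{thm:main} are points, Nadel vanishing produces sections in the usual way.

\begin{lemma}\label{lem:birational}
In the setting of Theorem~\ref{thm:main}, suppose that $d=0$. Let $\pi\colon X'\to X$ be a projective resolution, and let $M$ be a divisor on $X'$ such that $M-\pi^*L$ is big. Then $|K_{X'}+M|$ defines a birational map.
\end{lemma}

\begin{proof}
Write $M-\pi^*L\sim_\QQ B+G$, with $B$ ample and $G$ effective. Choose a very ample divisor $H'$ on $X'$, and a rational number $\delta>0$ such that $B-\delta H'$ is ample. Let $x\neq y$ be any two points as in Theorem~\ref{thm:main} that lie outside the images of $G$ and of the exceptional locus. We regard them as points of $X'$.

Take $D$ as in (ii) and (iii). For a small rational number $\eta>0$, consider the multiplier ideal
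\[
\JJ=\JJ\bigl(X',\,(1-\eta)\pi^*D+G;\ \mathfrak m_x^{\delta}\bigr).
\]
It is trivial on a punctured neighborhood of $x$, because $(1-\eta)D$ is klt at $x$. There is a prime divisor $E$ over $X$ with center $\{x\}$ and $\ord_E(D)=A(E)$. Hence $\JJ$ is nontrivial at $x$ once $\eta A(E)\leq\delta$. For small $\eta$, it is also nontrivial at $y$.

The sheaf $\mathfrak m_x\otimes\OO_{X'}(H')$ is globally generated, and
\[
M-(1-\eta)\pi^*D-G-\delta H'\sim_\QQ(B-\delta H')+\eta\,\pi^*L
\]
is ample. By Nadel vanishing \cite[\S9.4]{Lazarsfeld}, $H^1\bigl(X',\OO_{X'}(K_{X'}+M)\otimes\JJ\bigr)=0$. Since $x$ is an isolated point of the subscheme defined by $\JJ$, some section of $K_{X'}+M$ vanishes at $y$ but not at $x$.

The map defined by $|K_{X'}+M|$ is thus injective outside a countable union of proper subvarieties, and is therefore birational onto its image.
\end{proof}

Theorem~\ref{thm:reider} is the case $M=L$ of the following result, which also applies to $|K_X+\lceil L\rceil|$ for $\QQ$-divisors.

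\begin{theorem}
Let $X$ be a smooth projective variety of dimension $n$, and let $L$ be a nef $\QQ$-divisor with $L^n>(n+1)^n$. Let $M$ be a divisor such that $M-L$ is pseudo-effective. If $|K_X+M|$ is not birational, then $X$ has a rational fibration whose general fiber $F$ has dimension $0<d<n$ and satisfies $L^d\cdot F<(n+1)^d$.
\end{theorem}

\begin{proof}
Since $L$ is big, there is an ample $\QQ$-divisor $B$ such that $L-B$ is pseudo-effective. For small rational $\varepsilon>0$, the $\QQ$-divisor
\[
L_\varepsilon=(1-2\varepsilon)L+\varepsilon B
\]
is ample, and $M-L_\varepsilon=(M-L)+\varepsilon(L-B)+\varepsilon L$ is big.

We can choose $\gamma$ and $T$ so that \eqref{eq:constants} holds for $L_\varepsilon$ for all small $\varepsilon$. The number $\mu<n+1$ in \eqref{eq:mu} is then independent of $\varepsilon$. Fix $\varepsilon$ so small that $\mu<(1-2\varepsilon)(n+1)$, and apply Theorem~\ref{thm:main} to $L_\varepsilon$. By Lemma~\ref{lem:birational}, the fibers have dimension $d>0$. Since $L$ and $B$ are nef,
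\[
(1-2\varepsilon)^d\,L^d\cdot F\leq L_\varepsilon^d\cdot F<\mu^d ,
\]
and the assertion follows.
\end{proof}

\subsection{Pluricanonical maps and Fano varieties}

We use Kawamata's subadjunction theorem \cite{Kawamata} in the following form, which is obtained from \cite[\S8.6]{KollarAdj} by the tie-breaking procedure in \cite[\S8.7]{KollarAdj}.

\begin{theorem}\label{thm:subadjunction}
Let $X$ be a projective klt variety, and $D$ an effective $\QQ$-Cartier $\QQ$-divisor. Let $F$ be an lc center of $(X,D)$, the pair being lc at the generic point of $F$, and let $F^\nu\to F$ be the normalization. For every ample $\QQ$-divisor $B$, there is an effective $\QQ$-divisor $\Delta$ on $F^\nu$ with
\[
K_{F^\nu}+\Delta\sim_\QQ(K_X+D+B)|_{F^\nu}.
\]
\end{theorem}

\begin{proof}[Proof of Corollary~\ref{cor:pluri}]
By \cite{BCHM}, the canonical model $X_c$ of $X$ exists. Its canonical divisor $K$ is ample, and $K^n=\vol(X)$. We may assume that $\pi\colon X\to X_c$ is a morphism.

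Apply Theorem~\ref{thm:main} on $X_c$ to $L=t(m-1)K$, where $t<1$ is rational and close to $1$. As above, $\mu$ can be chosen independently of $t$, and so we may assume that $\mu<t(n+1)$. The divisor $(m-1)K_X-\pi^*L$ is big, because $X_c$ has canonical singularities. By Lemma~\ref{lem:birational}, a very general fiber $F$ has dimension $d>0$, and hence
\[
(m-1)^d\,K^d\cdot F<(\mu/t)^d<(n+1)^d .
\]

Theorem~\ref{thm:subadjunction}, with $B=(1-t)(m-1)K$, gives $K_{F^\nu}+\Delta\sim_\QQ mK|_{F^\nu}$ with $\Delta\geq0$. Pluricanonical forms on a resolution $\widetilde F$ push forward to $F^\nu$. It follows that
\[
\vol(\widetilde F)\leq m^d\,K^d\cdot F<\Bigl(\frac{m(n+1)}{m-1}\Bigr)^d .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fano}]
Apply Theorem~\ref{thm:main} to $L=-tK_X$, where $t<1$ is rational and so close to $1$ that $L^n>(n+1)^n$ and $\mu<t(n+1)$. In \S\ref{scn:strategy}, choose $q$ so that $qL$ is an integral multiple of $-K_X$. By Proposition~\ref{prop:fibration}, the fibration $f\colon X\dashrightarrow Y$ is then $\Aut(X)$-equivariant.

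Let $\pi\colon X'\to X$ be a projective resolution, and put $M=\lceil-\pi^*K_X\rceil$. The divisor $M-\pi^*L$ is big. On the other hand, $K_{X'}+M=\lceil K_{X'}-\pi^*K_X\rceil$ is $\pi$-exceptional, so its space of sections has dimension at most one. By Lemma~\ref{lem:birational}, the fibers of $f$ have dimension $d>0$. They satisfy $(-K_X)^d\cdot F<(\mu/t)^d<(n+1)^d$.

Now apply Theorem~\ref{thm:subadjunction} to a very general fiber $F$, with $B=-\frac12(1-t)K_X$. We find that $-(K_{F^\nu}+\Delta)$ is ample for some $\Delta\geq0$. A general complete intersection curve in $F^\nu$ lies in the smooth locus, and $K_{F^\nu}$ has negative degree on it. By \cite{MM}, the variety $F$ is uniruled, and hence so is the general fiber.

Finally, we may choose $X'$ so that $X'\to Y$ is a morphism. Since $K_{X'}$ is not pseudo-effective over $Y$, the minimal model program over $Y$ yields a Mori fiber space \cite[Corollary~1.3.3]{BCHM}. Its base dominates $Y$, and so has positive dimension.
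\end{proof}

\end{document}
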